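\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Main Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}

\title[Non-constructible convex balls and matroid polytopes]{Convex balls and matroid polytopes need not be constructible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give obstructions to constructibility that survive in the presence of convexity. They come from large families of overlapping cycles and links, and from counting how often the two halves of a decomposition alternate along them. As a result we obtain a non-constructible rectilinear triangulation of the tetrahedron, a non-constructible complete simplicial fan in $\R^4$, and a non-constructible uniform matroid polytope of rank seven.
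\end{abstract}
\maketitle

\section{Introduction}

The boundary of a simplicial polytope is shellable~\cite{BrM}, and therefore constructible. Three classical families keep part of the convexity behind this theorem: rectilinear triangulations of convex polytopes, complete fans, and matroid polytopes (in the sense of oriented matroids). Rudin's triangulation of the tetrahedron is not shellable~\cite{Ru}, but it is constructible~\cite{PB}. For the other two families, Kleinschmidt and Onn~\cite{KO} called shellability an ``outstanding open question'', and proved partitionability instead. Benedetti and Menara~\cite{BM} have now shown that constructibility is strictly weaker than shellability even for spheres. So one may ask whether convexity guarantees at least this weaker property. As far as we know, this was undecided for all three families.

The known obstructions compare the bridge number of a knot or link with its number of edges \cite{HZ,EH,HS,BM}. No link with straight edges can violate these bounds, since a generic linear function has at most $\lfloor e/2\rfloor$ local maxima on an $e$-gon.

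We take from~\cite{BM} the idea of using links instead of knots. Here, as there, curves which are harmless one at a time can impose incompatible alternation patterns on the pieces they share. In~\cite{BM} these patterns come from the linear order of a shelling. A construction has no such order. However, one of its stages divides the sphere into a red and a blue ball of comparable size, and we can follow how the two colors alternate. A red cycle cannot link a blue cycle, and this gives the following bound.

\begin{main}\label{thm:A}
Let $H,H'$ be vertex-disjoint graphs in the $1$-skeleton of a $3$-sphere, with $v$ vertices in total. Fix a diagram of $H\cup H'$. Let $A$ be the matrix over $\F_2$ whose entry $A_{ef}$ counts how often the edge $f$ of $H'$ passes over the edge $e$ of $H$. If some PL $3$-ball contains $H$, and its interior misses $H'$, then $\operatorname{rank}A\le v$.
\end{main}

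The bound involves vertices and not edges, so dense graphs with straight edges can violate it. We weave four dense graphs through a fifth, in such a way that no balanced coloring satisfies all four bounds.

\begin{main}[Theorem~\ref{thm:ball}]\label{thm:B}
There is a rectilinear triangulation of the tetrahedron that is not constructible. There is also a complete simplicial fan in $\R^4$ whose $3$-sphere is not constructible.
\end{main}

Both dimensions are optimal, because $2$-balls and $2$-spheres are shellable.

For matroid polytopes we use other curves, namely the cycles that surround faces of codimension two. On such a cycle the color changes at most twice. Our cycles resemble the pair of hexagons $123456$ and $123654$ of~\cite[Main Theorem~C and Appendix~A]{BM}, one obtained from the other by reversing an arc. We show that next to many cycles of a cyclic polytope one can insert copies with an arc reversed. Each insertion is made in its own realization of the polytope, but a single oriented matroid accommodates them all.

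\begin{main}[Theorem~\ref{thm:om}]\label{thm:C}
There is a uniform matroid polytope of rank $7$ whose boundary $5$-sphere is not constructible.
\end{main}

The examples extend to all higher dimensions (Corollary~\ref{cor:dims}). In particular none of them is shellable, so the answer to the question of~\cite{KO} remains negative after weakening shellability to constructibility. For other recent counterexamples on oriented matroids, see~\cite{GK}. We do not decide constructibility in ranks $5$ and $6$. Our examples are large, but no proof uses a computer.

\section{Known facts on constructibility and oriented matroids}\label{sec:known}

A $d$-simplex is \emph{constructible}, and so is every union of two constructible $d$-complexes that meet in a constructible $(d-1)$-complex. Links of faces in constructible complexes are constructible. A constructible complex in which each ridge lies in at most two facets is a PL ball or a PL sphere. For these facts see~\cite[Sec.~11]{Bj} and~\cite{HZ}.

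\begin{definition}
A \emph{splitting} of a PL $d$-sphere is a coloring of its facets, red and blue, such that the facets of each color form a PL $d$-ball.
\end{definition}

Links of faces in a PL ball are PL balls or spheres. This has the following consequence.

\begin{proposition}\label{prop:conn}
Fix a splitting, and a face $\sigma$ of codimension at least two. Any two facets of the same color that contain $\sigma$ are joined by a path of adjacent facets of that color, all containing $\sigma$. In particular, around a face of codimension two the color changes at most twice.
\end{proposition}

Let $X=X_1\times\dots\times X_k$ be a finite set, and let $F$ be a map from $X$ to the facets of a sphere. A splitting colors $X$ via $F$. The \emph{influence} $I_i$ is the probability that a uniformly random point of $X$ changes color when its $i$-th coordinate is drawn again at random. The next statement combines two standard arguments: the balanced separator of a tree, and the Poincar\'e inequality for products. (For tree-like decompositions of spatial graphs by spheres, compare~\cite{LM}.)

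\begin{proposition}\label{prop:balanced}
Let $S$ be a constructible sphere, and suppose that $F$ takes no value on more than two thirds of $X$. Then $S$ has a splitting with $I_1+\dots+I_k\ge4/9$.
\end{proposition}
\begin{proof}
Let the weight of a subcomplex be the fraction of $X$ that $F$ maps into it. Start from $S$. As long as the current complex has weight above $2/3$, it is not a single facet, and we pass to the heavier of the two pieces in its construction. We stop at a constructible proper subcomplex $B$ of weight $\rho\in[1/3,2/3]$. This is a PL ball. By Newman's theorem~\cite[Cor.~3.13]{RS} the remaining facets also form a PL ball, so we have a splitting.

Two independent random points of $X$ differ in color with probability $2\rho(1-\rho)\ge4/9$. Turn the first point into the second, one coordinate at a time. The $i$-th step changes the color with probability $I_i$, whence the claim.
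\end{proof}

We need four facts on oriented matroids, all from~\cite{OM}. Let $E$ be a finite set with at least $r+2$ elements, and let $\chi$ be an alternating sign function on $E^r$.

\begin{enumerate}[label=\textup{(O\arabic*)},leftmargin=*,itemsep=2pt]
\item\label{O1} Suppose that on each $(r+2)$-subset of $E$, the function $\chi$ is the sign of the determinant of some vectors in general position in $\R^r$. Then $\chi$ satisfies the three-term Grassmann--Pl\"ucker relations, so it defines a uniform oriented matroid $M$ of rank $r$ \cite[Sec.~3.6]{OM}.
\item\label{O2} A \emph{facet} of a uniform $M$ is an $(r-1)$-set $B$ such that $\chi(B,\cdot)$ is constant on $E\setminus B$. If there is a facet, then $M$ is acyclic, and its facets form a PL $(r-2)$-sphere $\Delta(M)$ \cite[Sec.~4.3]{OM}. If every element lies in a facet, $M$ is a \emph{matroid polytope}.
\item\label{O3} The \emph{lexicographic extension} by $p=[e_1^{s_1},\dots,e_k^{s_k}]$, where $s_i=\pm$, is defined by letting $\chi(B,p)$ be the first nonzero value among the $s_i\chi(B,e_i)$, or $0$ if there is none. Every realization of $M$ extends to it, by $p=\sum_is_i\varepsilon^{i-1}e_i$ with $\varepsilon>0$ small. If $M$ is uniform and $e_1,\dots,e_k$ is a basis, the extension is uniform \cite[Sec.~7.2]{OM}.
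\item\label{O4} Let $M$ be uniform. An element $y$ is \emph{beneath} a facet $B$ of $M\setminus y$ if $B$ is a facet of $M$, and \emph{beyond} it otherwise. If the facets that $y$ is beyond form a ball, then $\Delta(M)$ arises from $\Delta(M\setminus y)$ by replacing this ball with the cone from $y$ over its boundary \cite[Sec.~9.2]{OM}.
\end{enumerate}

For example, let $\tau$ be a face of $\Delta(M)$. List the elements of $\tau$ with sign $+$, and complete the list to a basis using the sign $-$. The element obtained from~\ref{O3} is beyond exactly the facets containing $\tau$. So it performs the stellar subdivision of $\tau$. In a realization, it can be placed arbitrarily close to the first element of the list.

\section{Proof of Main Theorem A}

Let $C$ and $C'$ be the spaces of $1$-chains of $H$ and $H'$ over $\F_2$, and let $Z\subseteq C$ and $Z'\subseteq C'$ be the subspaces of cycles. We view $A$ as a bilinear form on $C\times C'$.

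\begin{lemma}\label{lem:unlinked}
Under the hypothesis of Main Theorem~\ref{thm:A}, the form $A$ vanishes on $Z\times Z'$.
\end{lemma}
\begin{proof}
Two cycles $\alpha\in Z$ and $\beta\in Z'$ are disjoint, and $A(\alpha,\beta)$ is their linking number modulo two. Let $B$ be the given ball. Using a thin collar of $\partial B$, push $\alpha$ into the interior of $B$ without meeting $\beta$. There $\alpha$ bounds a $2$-chain, which misses $\beta$. Hence the linking number is zero.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thm:A}]
The space $Z$ is the kernel of the boundary map, so its codimension is at most the number of vertices of $H$. The same holds for $Z'$ and $H'$. By Lemma~\ref{lem:unlinked},
\[
\operatorname{rank}A\ \le\ \operatorname{codim}Z+\operatorname{codim}Z'\ \le\ v.\qedhere
\]
\end{proof}

\section{Proof of Main Theorem B}

We begin with a graph in $\R^3$, which we later complete to a triangulation. Put $m=154$ and $n=m^2$. Each $u\in\{0,\dots,n-1\}$ has two digits in base $m$; let $\bar u$ be the number obtained by exchanging them. Let $H_0$ be the complete bipartite graph, with straight edges, between the points
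\[
a_u=(n+1)\cdot(0,\bar u,u)\qquad\text{and}\qquad b_v=(n+1)\cdot(1,\bar v,v),\qquad 0\le u,v<n.
\]
The four digits of $u$ and $v$ identify the edge set of $H_0$ with $X=\{0,\dots,m-1\}^4$. The edge $a_ub_v$ passes through the points $(1,h_2,h_1)$ and $(n,h_4,h_3)$, where
\[
h_1=nu+v,\qquad h_2=n\bar u+\bar v,\qquad h_3=nv+u,\qquad h_4=n\bar v+\bar u .
\]
Each $h_i$ is a bijection from $X$ to $\{0,\dots,n^2-1\}$. Each of the four coordinates of $X$ is the last base-$m$ digit of exactly one $h_i$, and we call it the $i$-th coordinate.

Put $R=4n^4$. Let $H_1$ be the complete bipartite graph between the points
\[
(1,-R,\,2nk)\qquad\text{and}\qquad(1,R,\,2l+1),\qquad 0\le k,l<n,
\]
and write $f_t$ for its edge with $nk+l=t$. Wherever the second coordinate lies in $[0,n^2]$, the third coordinate along $f_t$ is within $1/4$ of $t+1/2$. So in the projection along the third axis, every $f_t$ crosses every edge $e$ of $H_0$ exactly once, and
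\begin{equation}\label{eq:over}
f_t\text{ passes over }e\quad\Longleftrightarrow\quad h_1(e)\le t .
\end{equation}
Obtain $H_2$ from $H_1$ by exchanging the last two coordinates. Obtain $H_3$ and $H_4$ from $H_1$ and $H_2$ by changing the first coordinate to $n$. Then \eqref{eq:over} holds for every $H_i$, with $h_i$ in place of $h_1$, provided that we project along the second axis for $i=2,4$.

These conditions are open. So we may move the vertices slightly into general position, after which $H_0,\dots,H_4$ are embedded and pairwise disjoint, and both projections are generic. Call their union $H_*$.

The next lemma is a special case of a classical extension result, cf.~\cite[Ch.~I]{Bing}. We prove it because it is essential here that no edge gets subdivided.

\begin{lemma}\label{lem:extend}
Every graph embedded with straight edges in the interior of a tetrahedron is a subcomplex of a rectilinear triangulation of that tetrahedron.
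\end{lemma}
\begin{proof}
For each edge $uv$ choose a small transversal triangle $w_1w_2w_3$ centered at its midpoint. The three tetrahedra $uvw_iw_{i+1}$ form a bipyramid. If the triangles are small enough, the bipyramids lie inside the big tetrahedron, and meet one another only in common endpoints of edges. Take a rectilinear triangulation in which all vertices of the graph, and all faces of these tetrahedra, are unions of simplices~\cite[Ch.~2]{RS}.

Now remove the interior of each bipyramid and refill it. First insert $uv$ as a single edge. Next, cone the triangulated boundary of each triangle $uvw_i$ from its barycenter. Finally, do the same for each tetrahedron $uvw_iw_{i+1}$.
\end{proof}

Let $K$ be a rectilinear triangulation of a large tetrahedron that has $H_*$ as a subcomplex. Let $S=K\cup(w*\partial K)$, where $w$ is a new vertex. This is a $3$-sphere, and we identify the complement of the point $w$ with $\R^3$, keeping $K$ fixed. For every edge $e$ of $H_*$ choose a facet $F(e)$ containing it. Given a splitting of $S$, we give $e$ the color of $F(e)$.

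\begin{lemma}\label{lem:changes}
Fix a splitting of $S$, and list the edges of $H_0$ in the order given by $h_i$. Then the color changes at most $17n$ times along the list.
\end{lemma}
\begin{proof}
Let $e_0,e_1,\dots$ be the list, and let $f_0,f_1,\dots$ be the edges of $H_i$. Call $t$ a \emph{change} if $e_t$ and $e_{t+1}$ differ in color, and let $N$ be the number of changes. By the symmetry between the colors, we may assume that $f_t$ is blue for at least $N/2$ changes $t$. Among these select the second, the fourth, and so on. This gives changes $t_1<\dots<t_\ell$ with $\ell\ge(N-2)/4$.

Put $t_0=-1$. For each $j$ there is a change $t$ with $t_{j-1}<t<t_j$. One of $e_t,e_{t+1}$ is red; call it $g_j$. Then $t_{j-1}<h_i(g_j)\le t_j$. By~\eqref{eq:over}, the blue edge $f_{t_k}$ passes over the red edge $g_j$ if and only if $j\le k$. The crossing matrix of these two sets of edges is therefore triangular, of rank $\ell$.

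The edges $g_j$ lie in the red ball, and the edges $f_{t_k}$ miss its interior. Together they have at most $4n$ vertices. Main Theorem~\ref{thm:A} gives $\ell\le4n$, so $N\le16n+2\le17n$.
\end{proof}

\begin{theorem}\label{thm:ball}
Neither $K$ nor $S$ is constructible. Moreover, $S$ is the sphere of a complete simplicial fan in $\R^4$.
\end{theorem}
\begin{proof}
Fix a splitting of $S$. The $m^3$ lines of $X$ in direction $i$ are disjoint blocks of consecutive edges in the order $h_i$. By Lemma~\ref{lem:changes}, at most $17m^2$ of them contain both colors. Hence $I_i\le17/m$, and
\[
I_1+I_2+I_3+I_4\ \le\ \frac{68}{154}\ <\ \frac49 .
\]
Since $F$ takes each value at most six times, Proposition~\ref{prop:balanced} shows that $S$ is not constructible. The $2$-sphere $\partial K$ and the cone over it are shellable. So if $K$ were constructible, $S$ would be too.

Finally, place $K$ in the hyperplane $x_4=1$ of $\R^4$, with $(0,0,0,1)$ in its interior, and put $w=(0,0,0,-1)$. The cones spanned by the faces of $S$ form a complete simplicial fan.
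\end{proof}

\section{Proof of Main Theorem C}

Let $M_{\mathrm{alt}}$ be the oriented matroid on $\{1,\dots,n\}$ of the vectors $(1,t_e,\dots,t_e^6)\in\R^7$, where $t_1<\dots<t_n$. It does not depend on the parameters $t_e$. It is also invariant under cyclic shifts, since a $7$-cycle is an even permutation. So we regard the ground set as the circle $\Z_n$, and we may let the parameters increase starting from any element. The sphere $\Gamma=\Delta(M_{\mathrm{alt}})$ is the boundary of the cyclic $6$-polytope. By Gale's evenness condition, its facets are the six-element sets
\[
[u,v,w]=\{u,u+1,\ v,v+1,\ w,w+1\}.
\]

Put $k=2500$. Choose $6k$ points of $\Z_n$, called \emph{posts}, and call \emph{gaps} the arcs between consecutive posts. For every ordered pair $(G,G')$ of distinct gaps and every post $s$, choose two new points $x\in G$ and $j\in G'$. We take $n$ large enough, and make these choices so that all the chosen points, posts included, are at distance at least $5$ from one another. Call
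\[
\tau=\{x,j,j+1\}
\]
the \emph{special triangle of type} $(G,G',s)$. Special triangles are pairwise disjoint faces of $\Gamma$, and no facet contains two of them.

In a realization, the \emph{functional} of a facet is the linear form, unique up to a positive factor, that vanishes on the facet and is positive on all other elements.

\begin{lemma}\label{lem:twist}
Let $\tau=\{x,j,j+1\}$ have type $(G,G',s)$. There are a realization of $M_{\mathrm{alt}}$ and a vector $d_\tau\in\R^7$ with the following property. For every triangle $\varphi$ of $\lk_\Gamma\tau$, the functional of $\tau\cup\varphi$ is nonzero on $d_\tau$; and the triangles for which it is negative form a disk $D_\tau$ with boundary cycle
\begin{equation}\label{eq:cycle}
x+1,\ x+2,\ \dots,\ s+1,\qquad x-1,\ x-2,\ \dots,\ s+2 ,
\end{equation}
where $j$ and $j+1$ are omitted.
\end{lemma}
\begin{proof}
List $\Z_n\setminus\tau$ in cyclic order as $r_0=x+1,\ r_1,\ \dots,\ r_{N+1}=x-1$, and let $r_p=s+1$. Choose parameters that increase along the circle starting from $x$, as follows. Put $t_x=-2$, $t_{x+1}=-3/2$ and $t_{x-1}=3/2$. Take $t_{x+2},\dots,t_{s+1}$ within $1/10$ of $-1$, and $t_{s+2},\dots,t_{x-2}$ within $1/10$ of $1$.

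Linear forms on $\R^7$ correspond to polynomials of degree at most six. Those vanishing on $\tau$ are the products $(t-t_x)(t-t_j)(t-t_{j+1})\,c(t)$ with $\deg c\le3$. Choose $d_\tau$ so that each such form takes on $d_\tau$ the value of the coefficient of $t^2$ in $c$.

Put $\sigma_i=t_{r_i}+t_{r_{i+1}}$. The link of $\tau$ has triangles of two kinds.
\begin{itemize}[nosep]
\item For $\varphi=\{r_0,r_i,r_{i+1}\}$, with $1\le i\le N$, the functional is the monic polynomial whose roots are the parameters of $\tau\cup\varphi$. Its value on $d_\tau$ is $3/2-\sigma_i$.
\item For $\varphi=\{r_i,r_{i+1},r_{N+1}\}$, with $0\le i\le N-1$, the functional is the negative of the corresponding monic polynomial. Its value on $d_\tau$ is $3/2+\sigma_i$.
\end{itemize}
We have $\sigma_i<-3/2$ for $i<p$, $|\sigma_p|<3/2$, and $\sigma_i>3/2$ for $i>p$. So no value is zero. The negative triangles form the cone from $r_0$ over the path $r_{p+1}\cdots r_{N+1}$, together with the cone from $r_{N+1}$ over the path $r_0\cdots r_p$. These two disks meet in the edge $r_0r_{N+1}$. Their union is a disk with boundary $r_0,\dots,r_p,r_{N+1},\dots,r_{p+1}$, which is~\eqref{eq:cycle}.
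\end{proof}

We now build the oriented matroid, in three steps.

\smallskip\noindent\emph{Step 1.} For each special triangle $\tau=\{x,j,j+1\}$ we make three stellar subdivisions, by uniform lexicographic extensions as in Section~\ref{sec:known}. Subdivide $\tau$ by $z_1$, then $\{j,j+1,z_1\}$ by $z_2$, and then $\{j+1,z_1,z_2\}$ by $z_3$. Let the three lists begin with $x$, $j$ and $j+1$, respectively. The triangle $T_\tau=\{z_1,z_2,z_3\}$ is now a face, and its link is $\lk_\Gamma\tau$. Call $M_1$ the resulting uniform matroid polytope.

\smallskip\noindent\emph{Step 2.} For each $\tau$ add the element $y_\tau=[z_1^+,z_2^+,z_3^+]$, and put $C_\tau=T_\tau\cup\{y_\tau\}$. Call the result $M_2$. The sets $C_\tau$ are pairwise disjoint circuits of $M_2$. By~\ref{O3}, a set $B\cup\{y_\tau\}$ is a basis, at the moment when $y_\tau$ is added, if and only if some $B\cup\{z_i\}$ is. By induction, a set of at most seven elements is dependent in $M_2$ if and only if it contains some $C_\tau$. It cannot contain two of them.

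For each $\tau$, extend the realization of Lemma~\ref{lem:twist} to a realization $R_\tau$ of all of $M_2$, using~\ref{O3}. Place $z_1,z_2,z_3$ so close to $x,j,j+1$ that, for every triangle $\varphi$ of the link, the functionals of $T_\tau\cup\varphi$ (in $M_1$) and of $\tau\cup\varphi$ have the same sign on $d_\tau$. Then perturb $d_\tau$, keeping these signs, so that it lies on no hyperplane spanned by vectors of $R_\tau$.

\smallskip\noindent\emph{Step 3.} Define an alternating sign function $\chi$ on $7$-tuples of distinct elements. If the tuple contains no $C_\tau$, take its sign in $M_2$. If it contains $C_\tau$, take the sign of its determinant in $R_\tau$, with the vector $y_\tau$ replaced by $d_\tau$. All these signs are nonzero.

\begin{lemma}\label{lem:om}
The function $\chi$ defines a uniform oriented matroid $M$ of rank $7$.
\end{lemma}
\begin{proof}
By~\ref{O1}, it suffices to realize $\chi$ on every set $W$ of nine elements. Such a set contains at most two of the circuits $C_\tau$. If it contains none, use any realization of $M_2$.

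If $W$ contains only $C_\tau$, use $R_\tau$, with $y_\tau$ moved to $y_\tau+\varepsilon d_\tau$ for a small $\varepsilon>0$. The nonzero determinants keep their signs. The others acquire the signs prescribed in Step~3, because $y_\tau$ lies in the span of $T_\tau$.

Suppose finally that $W=C_\tau\cup C_{\tau'}\cup\{w\}$. In both $R_\tau$ and $R_{\tau'}$, the set $T_\tau\cup T_{\tau'}\cup\{w\}$ is a basis, with the same orientation. In both, $y_\tau$ and $y_{\tau'}$ are strictly positive combinations of $T_\tau$ and $T_{\tau'}$, respectively. So there is an orientation-preserving linear isomorphism $\Phi$ that sends each vector of $W$ in $R_{\tau'}$ to a positive multiple of the corresponding vector in $R_\tau$. Use $R_\tau$, with $y_\tau$ moved to $y_\tau+\varepsilon d_\tau$ and $y_{\tau'}$ moved to $y_{\tau'}+\varepsilon\Phi(d_{\tau'})$. Every determinant that was zero now has a nonzero term of order $\varepsilon$, with the prescribed sign.
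\end{proof}

\begin{proposition}\label{prop:faces}
$M$ is a matroid polytope. The sphere $\Delta=\Delta(M)$ arises from $\Gamma$ by retriangulating the star of each special triangle $\tau$, keeping its boundary, with the elements of $C_\tau$ as interior vertices. The set $C_\tau$ is a face of $\Delta$, and its link is the cycle~\eqref{eq:cycle}.
\end{proposition}
\begin{proof}
Deleting all the $y_\tau$ from $M$ gives $M_1$. We put them back one at a time, and claim that $y_\tau$ is beyond exactly the facets of $T_\tau*D_\tau$. By induction, the previous steps changed only the stars of other special triangles. Let $B$ be a facet of the current sphere; note that $y_\tau\notin B$.

If $B\supset T_\tau$, then $B=T_\tau\cup\varphi$ with $\varphi\in\lk_\Gamma\tau$. By Step~3, $y_\tau$ is beyond $B$ if and only if the functional of $B$ is negative on $d_\tau$, that is, if and only if $\varphi\in D_\tau$.

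If $B\not\supset T_\tau$, the four signs $\chi(B,e)$, for $e\in C_\tau$, are those of a single linear form in a single realization of $M_2$. Indeed, if $B$ contains no $C_{\tau'}$, take $\det(B,\cdot)$ in $R_\tau$. If $B$ contains $C_{\tau'}$, take $\det(B,\cdot)$ in $R_{\tau'}$, with $y_{\tau'}$ replaced by $d_{\tau'}$. In either realization $y_\tau$ is a strictly positive combination of $T_\tau$. The form vanishes on $T_\tau\cap B$, and has constant sign on the nonempty set $T_\tau\setminus B$. So it has that sign on $y_\tau$, and $y_\tau$ is beneath $B$.

This proves the claim. By~\ref{O4}, the ball $T_\tau*D_\tau$ is replaced with
\[
(y_\tau*\partial T_\tau*D_\tau)\ \cup\ (C_\tau*\partial D_\tau).
\]
No vertex disappears, and the link of $C_\tau$ is $\partial D_\tau$.
\end{proof}

From now on, fix a splitting of $\Delta$. If $p\ne q$ are posts, a facet of $\Gamma$ containing $\{p,p+1,q,q+1\}$ contains no special triangle. So the facets around this face of codimension two are the same in $\Gamma$ and in $\Delta$. We call their cyclic sequence the \emph{row} of $p,q$. It visits the facets $[p,q,v]$ in the cyclic order of $v$.

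To compare the colors on a row with those on a cycle~\eqref{eq:cycle}, we enclose the latter. A \emph{cell} is an unordered pair $\{G,G'\}$ of gaps, running from $p$ to $p^+$ and from $q$ to $q^+$, where these four posts are distinct. A \emph{level} for the cell is any other post $r$. The \emph{frame} of the cell at level $r$ consists of the facets $[u,v,r]$ with $(u,v)$ on the boundary of the rectangle $[p,p^+]\times[q,q^+]$. Its four sides lie on rows, so these are facets of $\Delta$.

In $\Gamma$, consider the facets $[u,v,r]$ with $(u,v)$ in the interior of the rectangle. The facets adjacent to $[u,v,r]$ that contain $\{r,r+1\}$ are $[u\pm1,v,r]$ and $[u,v\pm1,r]$. Passing to $\Delta$ changes this region only as follows. For each special $\tau=\{x,j,j+1\}$ with one of $x,j$ in $G$ and the other in $G'$, the two facets $[x-1,j,r]$ and $[x,j,r]$ are replaced by the facets containing $\{r,r+1\}$ in the retriangulated star of $\tau$. In the link of $\{r,r+1\}$, this replaces a ball by another with the same boundary.

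Call the resulting set of facets the \emph{inside} of the cell at level $r$. It has three properties:
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item a facet that contains $\{r,r+1\}$ and is adjacent to the inside belongs to the inside or to the frame;
\item at a given level, the insides of distinct cells are disjoint;
\item the inside contains $C_\tau\cup\{r,r+1\}$ for every $\tau$ of type $(G,G',s)$ or $(G',G,s)$.
\end{enumerate}
For (iii), note that $\{r,r+1\}$ is an edge of~\eqref{eq:cycle} for every post $r$. Call the level $r$ \emph{good} for the cell if all facets of the frame and of the inside have the same color, and \emph{bad} otherwise.

\begin{lemma}\label{lem:bad}
Each post $r$ is a bad level for at most $30k$ cells.
\end{lemma}
\begin{proof}
If a frame has both colors, the color changes between two consecutive facets on one of its sides. This side lies on the row of $p,r$ for some post $p$. There are fewer than $6k$ such rows. Each has at most two color changes, by Proposition~\ref{prop:conn}, and each change lies on at most two frames. This accounts for at most $24k$ cells.

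Suppose instead that the frame is red, and that the inside has a blue facet. By (i) and Proposition~\ref{prop:conn}, all blue facets containing $\{r,r+1\}$ belong to this inside. By (ii), this happens for at most one cell. The same holds with the colors exchanged. The total is at most $24k+2\le30k$.
\end{proof}

Divide the posts into six blocks of $k$ consecutive posts, named $A_1,Z_1,A_2,Z_2,A_3,Z_3$ in cyclic order.

\begin{lemma}\label{lem:line}
Let $p\in A_1$ and $q\in A_2$, and let $G,G'$ be the gaps that follow them. Suppose that the cell $\{G,G'\}$ has $b$ bad levels. Then one of the two colors occurs at most $b+1$ times among the facets $[p,q,r]$ with $r\in A_3$.
\end{lemma}
\begin{proof}
At least $k-1$ posts of $Z_1$ are levels. If they are all bad, then $b+1\ge k$, and there is nothing to prove. So let $z\in Z_1$ be a good level. Give each good level $r$ the color of $[p,q,r]$, which is a corner of the frame. By (iii), this is also the color of $C_\tau\cup\{r,r+1\}$, for every $\tau$ of type $(G,G',s)$ or $(G',G,s)$.

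It suffices to show that some color occurs at most once among the good levels in $A_3$. Suppose not, and say that $z$ is red. Then $A_3$ has two blue good levels $s<s'$ and a red good level $r$, where $<$ is the order along $A_3$. There are three cases.

If $s<r<s'$, the row of $p,q$ visits the four levels in the cyclic order $z,s,r,s'$.

If $s<s'<r$, take $\tau$ of type $(G,G',s)$. Starting from $x\in G$, the levels occur on the circle as $z,s,s',r$. The cycle~\eqref{eq:cycle} reverses everything after $s+1$, so it visits them as $z,s,r,s'$.

If $r<s<s'$, take $\tau$ of type $(G',G,s)$. Starting from $x\in G'$, the levels occur as $r,s,s',z$. So the cycle~\eqref{eq:cycle} visits them as $r,s,z,s'$.

In each case we find red, blue, red, blue around a face of codimension two. This contradicts Proposition~\ref{prop:conn}.
\end{proof}

\begin{theorem}\label{thm:om}
The $5$-sphere $\Delta(M)$ is not constructible.
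\end{theorem}
\begin{proof}
Let $X=A_1\times A_2\times A_3$ and $F(p,q,r)=[p,q,r]$; this map is injective. Fix any splitting. By Lemma~\ref{lem:bad}, there are at most $180k^2$ pairs consisting of a cell and a bad level. The $k^2$ pairs $(p,q)\in A_1\times A_2$ give distinct cells, so the average of $b$ over them is at most $180$.

By Lemma~\ref{lem:line}, for fixed $(p,q)$, drawing $r$ again changes the color with probability at most $2(b+1)/k$. Hence $I_3\le362/k$. Rotating the names of the blocks gives the same bound for $I_1$ and $I_2$. Thus
\[
I_1+I_2+I_3\ \le\ \frac{1086}{2500}\ <\ \frac49
\]
for every splitting. By Proposition~\ref{prop:balanced}, $\Delta(M)$ is not constructible.
\end{proof}

\begin{corollary}\label{cor:dims}
There are non-constructible rectilinear triangulations of the $d$-simplex for all $d\ge3$, non-constructible complete simplicial fans in $\R^d$ for all $d\ge4$, and non-constructible uniform matroid polytopes of every rank $r\ge7$.
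\end{corollary}
\begin{proof}
Since constructibility passes to links, it is enough to realize each example as a vertex link in the next dimension. For triangulations take the cone, and for fans take the suspension. For a uniform matroid polytope $M$, add an element $v$ to the dual of $M$ by a uniform lexicographic extension, and dualize again. This gives a uniform $M'$, of rank one higher, with $M'/v=M$. The facets of $M'$ containing $v$ are the sets $B\cup\{v\}$, where $B$ is a facet of $M$. So $M'$ is a matroid polytope, and the link of $v$ is $\Delta(M)$.
\end{proof}

\begin{remark}
The cell complex dual to $\Delta(M)$ is the boundary of a tope, and is therefore shellable~\cite[Sec.~4.3]{OM}. So the dual of a shellable regular cell decomposition of a sphere can be a simplicial sphere that is not even constructible.
\end{remark}

\begin{remark}
Matroid polytopes of rank at most $4$ are shellable, since their spheres have dimension at most two. Our construction does not reach ranks $5$ and $6$: the count in Lemma~\ref{lem:bad} needs the three free pairs of a facet $[u,v,w]$. We do not know whether all matroid polytopes of these two ranks are constructible.
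\end{remark}

\end{document}
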